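# Positivity of spherical Kazhdan–Lusztig polynomials for Kac–Moody groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Kazhdan–Lusztig basis of the spherical Hecke algebra of any split symmetrizable Kac–Moody group over a local field has nonnegative coefficients. We also prove that Lusztig's $q$-analogue of weight multiplicity has nonnegative coefficients at every dominant weight of every integrable highest weight module of a symmetrizable Kac–Moody algebra. The first statement was known for reductive groups, and the second in finite and affine type. Both rest on an extension of Broer's vanishing theorem to all symmetrizable Kac–Moody algebras.

## 1. Introduction

### 1.1. The problem

Let $G$ be a split Kac–Moody group with symmetrizable Cartan matrix, over a non-archimedean local field with residue field $\mathbb F_q$. We assume that its simple roots are linearly independent, and likewise its simple coroots. Let $Y$ be its cocharacter lattice and $W$ its Weyl group.

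Let $\mathfrak g=\mathfrak n_-\oplus\mathfrak h\oplus\mathfrak n$ be the Langlands dual Kac–Moody algebra. Its simple roots $\alpha_i\in Y$, $i\in I$, are the simple coroots of $G$. Put $Q_+=\sum\mathbb N\alpha_i$, and write $\mu\le\lambda$ if $\lambda-\mu\in Q_+$. For dominant $\lambda\in Y$, let $L(\lambda)$ be the irreducible $\mathfrak g$-module of highest weight $\lambda$, and $\chi_\lambda$ its character. All series $\sum a_\nu e^\nu$ below are supported in a finite union of sets $\lambda-Q_+$.

Following Viswanath [Vis], put

$$
\Delta=\prod_{\alpha>0}\Big(\frac{1-e^{-\alpha}}{1-te^{-\alpha}}\Big)^{\dim\mathfrak g_\alpha},\qquad
P_\mu=\frac{\Delta^{-1}}{W_\mu(t)}\sum_{w\in W}e^{w\mu}\prod_{\alpha>0,\ w^{-1}\alpha<0}\frac{t-e^{-\alpha}}{1-te^{-\alpha}}.
$$

Here $\mu$ is dominant and $W_\mu(t)$ is the Poincaré series of its stabilizer. The Hall–Littlewood function $P_\mu$ is $W$-invariant, has leading term $e^\mu$, and has coefficients in $\mathbb Z[t]$.

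The spherical Hecke algebra of $G$, and its Satake isomorphism onto the ring of $W$-invariant series, were constructed in [BK, GR]. Let $T_\mu$ be the characteristic function of the double coset of $\mu$, scaled so that its Satake transform has leading term $e^\mu$. Bardy-Panse, Gaussent and Rousseau used their Iwahori–Hecke algebra [BGR16] to prove Macdonald's formula [BGR19], extending the affine case [BKP]:

$$
\operatorname{Sat}(T_\mu)=(P_\mu/P_0)\big|_{t=q^{-1}}.
$$

For reductive groups $P_0=1$. In general $P_0^{-1}$ is the *correction factor*, for which no closed formula is known in indefinite type; see [MPW].

The generic spherical Hecke algebra is therefore the ring of $W$-invariant series over $\mathbb Z[t^{\pm1}]$, with standard topological basis $T_\mu=P_\mu/P_0$. It has a ring involution that inverts $t$ and fixes each $e^\nu$. For reductive groups this is the Kazhdan–Lusztig involution [HKP, §7.7]. Define polynomials $M_{\lambda\mu}$ and $K_{\lambda\mu}$, for dominant $\mu\le\lambda$, by

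$$
\chi_\lambda=\sum_\mu M_{\lambda\mu}(t)\,T_\mu=\sum_\mu K_{\lambda\mu}(t)\,P_\mu .
$$

At $t=0$ we have $P_\mu=\chi_\mu$. By triangularity, $\chi_\lambda$ is the unique element of $T_\lambda+\sum_{\mu<\lambda}t\mathbb Z[t]\,T_\mu$ fixed by the involution. Thus the $\chi_\lambda$ form the Kazhdan–Lusztig basis, and the $M_{\lambda\mu}$ are the **spherical Kazhdan–Lusztig polynomials** of $G$.

The $K_{\lambda\mu}$ are the **Kostka–Foulkes polynomials**. They equal Lusztig's $q$-analogues of weight multiplicity [Vis]. In untwisted affine type, Braverman and Finkelberg [BF] conjectured that they compute intersection cohomology stalks on the double affine Grassmannian.

### 1.2. Results

**Theorem A.** *For all dominant $\mu\le\lambda$, the polynomial $M_{\lambda\mu}(t)$ has nonnegative coefficients, and $M_{\lambda\mu}(1)=\dim L(\lambda)_\mu$.*

In particular, the inverse Satake transform of $\chi_\lambda$ is a nonnegative function. Its support consists exactly of the double cosets of the dominant weights of $L(\lambda)$.

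Let $\mathfrak n^*$ be the restricted dual of $\mathfrak n$.

**Theorem B.** *Let $\mu$ be a dominant weight of $L(\lambda)$.*

1. *$H^p(\mathfrak n,\,L(\lambda)\otimes S(\mathfrak n^*))_\mu=0$ for all $p>0$.*
2. *$K_{\lambda\mu}(t)$ has nonnegative coefficients.*
3. *Let $D$ act on $L(\lambda)_{\mu+\gamma}$ by the height of $\gamma$, and put*
$$F^k=\{v\in L(\lambda)_\mu:\ (D^{-1}X)^{k+1}v=0\ \text{ for all }X\in\mathfrak n\}.$$
*Then $K_{\lambda\mu}(t)=\sum_k t^k\dim F^k/F^{k-1}$.*

The hypothesis of Theorem B is sharp: if $\mu$ is not a weight of $L(\lambda)$, then $K_{\lambda\mu}(1)=0$. For example, take the rank two Cartan matrix with both off-diagonal entries equal to $-a\le-2$, and let $\beta=\alpha_1+\alpha_2$. Then $K_{0,-\beta}=t^2-t$. For a fundamental weight $\lambda$ we get $K_{\lambda,\lambda-\beta}=t^2$ and $M_{\lambda,\lambda-\beta}=t$, so the two families differ.

### 1.3. Previous results

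In finite type $M=K$. Positivity is due to Lusztig [Lus] and Kato [Kat], and the filtration and vanishing theorems to Brylinski [Bry] and Broer [Bro].

Slofstra [Slo1], building on Fishel, Grojnowski and Teleman [FGT], proved the affine case of Theorem B, with the filtration described by the principal Heisenberg algebra. In indefinite type he treated the case where the support of $\lambda-\mu$ has components of finite or affine type. To my knowledge, the remaining cases of Theorem B were open, and Theorem A had not been proved in general for any infinite type.

For the full Iwahori–Hecke algebra, $R$-polynomials were defined in [Mut, HP] and a bar operation in [DLM]. That operation is not known to be an involution, and its level zero affine version is not one. The present paper concerns only the spherical algebra.

### 1.4. Method

We begin with a Bochner identity, a variant of the Laplacian computation in [Slo1, §4]. It contains a term involving the invariant form on $\mathfrak h$, which can be negative in indefinite type. The first new ingredient is that this term, added to the term coming from $\mu$, is always a sum of squares (Lemma 4.1). This gives Theorem B.

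For Theorem A we must also control $P_0$, whose coefficients have both signs. The second new ingredient realizes $P_0\Delta$ as the Euler characteristic of a differential graded algebra. This algebra has no cohomology in negative degrees, and it is built from integrable modules placed in nonpositive degrees. The two bounds together give positivity.

The construction uses Tate's method of killing cohomology classes. The rank one argument is modelled on Demazure's proof of Bott's theorem and on [Bro]. The use of two opposite bounds is inspired by [Bez].

## 2. Preliminaries

We work with the split real form of $\mathfrak g$ and put $\mathfrak b=\mathfrak h\oplus\mathfrak n$. Fix a nondegenerate invariant form with $(\alpha_i,\alpha_i)>0$, and use it to identify $\mathfrak h$ with $\mathfrak h^*$. Let $\sigma$ be the anti-involution that fixes $\mathfrak h$ and exchanges the Chevalley generators.

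Supports of elements of the root lattice are regarded as subdiagrams of the Dynkin diagram. For dominant $\mu\le\lambda$, a **bad component** of $(\lambda,\mu)$ is a connected component $\Gamma$ of $\operatorname{supp}(\lambda-\mu)$ with $(\lambda,\alpha_i)=0$ for all $i\in\Gamma$.

We use the following known results.

**(F1)** The form $(x,\sigma y)$ is positive definite on $\mathfrak n$. Each $L(\lambda)$ has an inner product for which $x$ is adjoint to $\sigma x$ [Kac, Theorem 11.7].

**(F2)** Integrable modules in category $\mathcal O$ are direct sums of modules $L(\lambda)$. A dominant $\mu\le\lambda$ is a weight of $L(\lambda)$ if and only if $(\lambda,\mu)$ has no bad component [Kac, Theorem 10.7, Proposition 11.2].

**(F3)** Let $\Gamma$ be connected, and let $0\ne\beta\in Q_+$ be supported in $\Gamma$. If $(\beta,\alpha_i)=0$ for all $i\in\Gamma$, then $\Gamma$ is affine. If $\Gamma$ is affine and $(\beta,\alpha_i)\le0$ for all $i\in\Gamma$, then $\beta$ is a multiple of the null root of $\Gamma$ [Kac, Theorem 4.3].

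**(F4)** The weights of $H^p(\mathfrak n,L(\lambda))$ are the $w(\lambda+\rho)-\rho$ with $\ell(w)=p$, each occurring once [GL]. So the only cohomology of dominant weight is the highest weight line in degree $0$.

**(F5)** Let $N\subset L(\lambda)$ be a Demazure module, that is, the $\mathfrak b$-module generated by an extremal vector. Let $N'$ be the module it generates under the $i$-th $\mathfrak{sl}_2$. Then $N'$ is a Demazure module, both are finite-dimensional, and
$$\dim N'=\sum_\nu(\langle\nu,\alpha_i^\vee\rangle+1)\dim N_\nu .$$
This follows from the Demazure character formula of Kumar and Mathieu [Kum, §8.2].

**(F6)** Let $\mathfrak g$ be affine, with null root $\delta$. Then $\bigoplus_{n\ge0}H^*(\mathfrak n,S(\mathfrak n^*))_{-n\delta}$ is a free graded-commutative algebra. Its generators can be chosen homogeneous, of cohomological degree $0$ or $1$ and of positive symmetric degree. This strong Macdonald theorem is due to Frenkel and Teleman [FT] in the untwisted case and to Slofstra [Slo2, Theorem 2.6] in general.

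The *dominant part* of a series is the sum of its terms with dominant exponent.

**Lemma 2.1.** *We have $K_{\lambda\mu}=[e^\mu]\,\chi_\lambda\Delta$ and $M_{\lambda\mu}=[e^\mu]\,\chi_\lambda P_0\Delta$. Moreover, $P_0$ is the only $W$-invariant series whose product with $\Delta$ has dominant part $1$.*

*Proof.* An exponent in the $w$-term of $P_\mu\Delta$ has the form $\nu=w\mu-\sum n_\alpha\alpha$, with $n_\alpha\ge0$, $\alpha>0$ and $w^{-1}\alpha<0$. If $\nu$ is dominant, then
$$\mu\le w^{-1}\nu\le\nu\le w\mu\le\mu .$$
Hence $w\mu=\mu$ and all $n_\alpha$ vanish. So the dominant part of $P_\mu\Delta$ is $e^\mu$, which gives both formulas.

A maximal exponent of a nonzero $W$-invariant series is dominant, and its coefficient is unchanged on multiplying by $\Delta$. This gives uniqueness. ∎

At $t=1$ we have $\Delta=1$, so the same uniqueness argument gives $P_0|_{t=1}=1$. Therefore
$$K_{\lambda\mu}(1)=M_{\lambda\mu}(1)=\dim L(\lambda)_\mu. \tag{2.1}$$

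**Lemma 2.2.** *Let $\mu\le\lambda'\le\lambda$ be dominant. Every bad component of $(\lambda',\mu)$ is a bad component of $(\lambda,\mu)$.*

*Proof.* Let $\Gamma$ be a bad component of $(\lambda',\mu)$, and let $\gamma$ be the part of $\lambda'-\mu$ supported on $\Gamma$. For $i\in\Gamma$ we have $(\gamma,\alpha_i)=-(\mu,\alpha_i)\le0$. For $i\notin\Gamma$ we also have $(\gamma,\alpha_i)\le0$, strictly if $i$ is adjacent to $\Gamma$. Thus
$$0=(\lambda',\gamma)=(\lambda,\gamma)+(\lambda-\lambda',-\gamma)$$
is a sum of two nonnegative terms. The vanishing of the first says that $\lambda$ vanishes on $\Gamma$. The vanishing of the second says that $\operatorname{supp}(\lambda-\lambda')$ has no vertex outside $\Gamma$ adjacent to $\Gamma$. ∎

## 3. A Bochner identity

Choose a basis $e_a$ of $\mathfrak n$ consisting of root vectors and orthonormal for (F1). Let $\alpha_a$ be the root of $e_a$, let $\ell_a$ be its height, and put $f_a=\sigma e_a$. We use the index $a=i$ for the simple root $\alpha_i$. Write $[e_a,e_b]=\sum_cC_{ab}^ce_c$. Invariance of the form gives
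$$[e_a,f_b]=\delta_{ab}\alpha_a+\sum_c\big(C_{ca}^bf_c+C_{cb}^ae_c\big). \tag{3.1}$$

Let $S=S(\mathfrak n^*)$ and $\Lambda=\Lambda(\mathfrak n^*)$, with generators $x_a$ and $\xi_a$ dual to $e_a$. Both generators have weight $-\alpha_a$. For a module $V$ in category $\mathcal O$, let
$$\Omega(V)=V\otimes S\otimes\Lambda$$
be the Chevalley–Eilenberg complex of $\mathfrak n$ with coefficients in $V\otimes S$. Its weight spaces are finite-dimensional subcomplexes. The differential preserves the degree in the $x_a$, which we call the *internal degree*.

Put $\eta_a=\ell_a\xi_a$. Let $\nabla_a$ act on $\Omega(V)$ by the Leibniz rule, as $e_a$ on $V$ and by
$$\nabla_ax_c=-\sum_bC_{ab}^cx_b,\qquad \nabla_a\eta_c=-\sum_bC_{ab}^c\eta_b .$$
Since $C_{ab}^c\neq0$ implies $\ell_c=\ell_a+\ell_b$, the formula $d\xi_c=-\frac12\sum C_{ab}^c\xi_a\xi_b$ is equivalent to $d\eta_c=-\sum C_{ab}^c\xi_a\eta_b$. Hence
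$$d=\sum_a\ell_a^{-1}\eta_a\nabla_a .$$

Now take $V=L(\lambda)$ with the inner product of (F1). Make the monomials in $S$ and $\Lambda$ orthogonal, with
$$\|x^m\|^2=m!=\prod_a m_a!,\qquad \|\eta_{a_1}\cdots\eta_{a_p}\|^2=\ell_{a_1}\cdots\ell_{a_p}.$$
Put $\partial_a=\partial/\partial x_a$ and $\iota_a=\partial/\partial\eta_a$. The adjoints are $x_a^\dagger=\partial_a$, $\eta_a^\dagger=\ell_a\iota_a$ and $d^\dagger=\sum\nabla_a^\dagger\iota_a$.

**Proposition 3.1.** *Let $u\in\Omega(L(\lambda))_\mu$ and $u_a=\iota_au$. Then*
$$\|du\|^2+\|d^\dagger u\|^2=\sum_a\ell_a^{-1}\|\nabla_au\|^2+\sum_r\Big\|\sum_{a,c}C_{rc}^ax_cu_a\Big\|^2+Q(u),$$
*where*
$$Q(u)=\sum_a(\mu,\alpha_a)\|u_a\|^2+\sum_{a,b}(\alpha_a,\alpha_b)\langle x_au_a,x_bu_b\rangle .$$

*Proof.* All sums are finite for weight reasons. Extend $\nabla$ linearly to $\mathfrak g$ by $\nabla(e_a)=\nabla_a$, $\nabla(f_a)=\nabla_a^\dagger$ and the weight action of $\mathfrak h$. Put
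$$\Theta(x,y)=[\nabla(x),\nabla(y)]-\nabla([x,y]),\qquad\Theta_{ab}=\Theta(e_a,f_b),\qquad w_{ab}=\sum_cC_{ab}^cu_c .$$
We have $w_{ba}=-w_{ab}$ and $\iota_b\nabla_au=\nabla_au_b-w_{ab}$. Therefore
$$\|du\|^2=\sum_a\ell_a^{-1}\|\nabla_au\|^2-\sum_{a,b}\langle\nabla_au_b-w_{ab},\ \nabla_bu_a+w_{ab}\rangle,$$
$$\|d^\dagger u\|^2=\sum_{a,b}\langle\nabla_bu_a,\nabla_au_b\rangle+\sum_{a,b}\big\langle u_a,\ \big(\nabla([e_a,f_b])+\Theta_{ab}\big)u_b\big\rangle .$$
Since $u_a$ has weight $\mu+\alpha_a$, formula (3.1) gives
$$\sum_{a,b}\langle u_a,\nabla([e_a,f_b])u_b\rangle=\sum_a(\mu+\alpha_a,\alpha_a)\|u_a\|^2+2\sum_{a,b}\langle\nabla_au_b,w_{ab}\rangle .$$
Adding, we find that $\|du\|^2+\|d^\dagger u\|^2$ equals
$$\sum_a\ell_a^{-1}\|\nabla_au\|^2+\sum_a(\mu+\alpha_a,\alpha_a)\|u_a\|^2+\sum_{a,b}\|w_{ab}\|^2+\sum_{a,b}\langle u_a,\Theta_{ab}u_b\rangle. \tag{3.2}$$

The operator $\Theta_{ab}$ is a sum of contributions from the three tensor factors. The one from $L(\lambda)$ is zero. The other two are derivations $\Theta^\Lambda_{ab}$ and $\Theta^S_{ab}$. Below, the subscripts $-$ and $\mathfrak b$ denote the projections for $\mathfrak g=\mathfrak n_-\oplus\mathfrak b$.

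*The exterior factor.* Identify $\eta_c$ with $f_c$. For $x\in\mathfrak b$ and $y,z\in\mathfrak n_-$ we have $\nabla(x)z=[x,z]_-$ and $\nabla(y)z=\ell^{-1}[y,\ell z]$, where $\ell f_c=\ell_cf_c$. In particular $\nabla(y)z-\nabla(z)y=[y,z]$. Using this three times gives, for $x\in\mathfrak n$,
$$\Theta^\Lambda(x,y)z-\Theta^\Lambda(x,z)y=\big([x,[y,z]]-[y,[x,z]]-[[x,y],z]\big)_-=0 .$$
So $\Theta^\Lambda_{ab}\eta_c$ is symmetric in $b$ and $c$. Hence
$$\sum_b\Theta^\Lambda_{ab}u_b=\sum_{b,c}(\Theta^\Lambda_{ab}\eta_c)\,\iota_c\iota_bu=0 .$$

*The symmetric factor.* Identify $x_c$ with $f_c$. Now $\nabla(g)z=[g,z]_-$ for every $g\in\mathfrak g$. Hence $\Theta^S_{ab}f_c=[f_b,[e_a,f_c]_{\mathfrak b}]_-$. The coefficient of $f_s$ in this is $([e_a,f_c]_{\mathfrak b},[e_s,f_b])$. By (3.1),
$$\Theta^S_{ab}=(\alpha_a,\alpha_b)\,x_b\partial_a+\sum_{r,c,s}C_{rc}^aC_{rs}^b\,x_s\partial_c .$$
Substituting $x_s\partial_c=\partial_cx_s-\delta_{cs}$ shows that $\sum\langle u_a,\Theta^S_{ab}u_b\rangle$ equals
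$$\sum_{a,b}(\alpha_a,\alpha_b)\langle x_au_a,x_bu_b\rangle-\sum_a(\alpha_a,\alpha_a)\|u_a\|^2+\sum_r\Big\|\sum_{a,c}C_{rc}^ax_cu_a\Big\|^2-\sum_{r,c}\|w_{rc}\|^2 .$$
Inserting this in (3.2) proves the identity. ∎

## 4. The vanishing theorem

Fix dominant $\mu\le\lambda$. Write $\beta=\lambda-\mu=\sum\beta_i\alpha_i$ and $\alpha_a=\sum_ik_{ai}\alpha_i$. Let $m=(m_a)$ be a family of nonnegative integers such that
$$r=\beta-\sum_am_a\alpha_a=\sum_ir_i\alpha_i\ \in Q_+ .$$
For real numbers $z=(z_a)$, put
$$Q_m(z)=\sum_am_a(\mu,\alpha_a)z_a^2+(\zeta,\zeta),\qquad\zeta=\sum_am_az_a\alpha_a .$$
For $i\in\operatorname{supp}\beta$, define
$$\bar z_i=\frac1{\beta_i}\sum_am_ak_{ai}z_a,\qquad v_i=\sum_am_ak_{ai}(z_a-\bar z_i)^2+r_i\bar z_i^2 .$$
These are the mean and the total squared deviation of a list of $\beta_i$ numbers: each $z_a$ repeated $m_ak_{ai}$ times, followed by $r_i$ zeros.

**Lemma 4.1.** *With $i,j$ running over $\operatorname{supp}\beta$,*
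$$Q_m(z)=\sum_i(\mu,\alpha_i)\,v_i+\sum_i\beta_i(\lambda,\alpha_i)\,\bar z_i^2+\sum_{i<j}\beta_i\beta_j\,|(\alpha_i,\alpha_j)|\,(\bar z_i-\bar z_j)^2 .$$
*In particular $Q_m(z)\ge0$.*

*Proof.* We have $\sum_am_ak_{ai}z_a^2=v_i+\beta_i\bar z_i^2$ and $\zeta=\sum\beta_i\bar z_i\alpha_i$. Substitute these, and use $\mu=\lambda-\beta$ in the coefficient of $\bar z_i^2$. This gives the first two sums, plus
$$\sum_{i,j}\beta_i\beta_j(\alpha_i,\alpha_j)(\bar z_i\bar z_j-\bar z_i^2).$$
The diagonal terms vanish. Since $(\alpha_i,\alpha_j)\le0$ for $i\ne j$, the other terms combine into the third sum. ∎

**Theorem 4.2.**

*(a) If $(\lambda,\mu)$ has no bad component, then $H^p(\Omega(L(\lambda))_\mu)=0$ for $p\ge1$.*

*(b) If $\lambda=0$ and $\operatorname{supp}\mu$ is connected and not affine, then $H^p(\Omega(L(0))_\mu)=0$ for $p\ge2$.*

*Proof.* We may assume $\beta\neq0$. Put $J=\{i\in\operatorname{supp}\beta:(\mu,\alpha_i)=0\}$. Call an index $a$ *inner* if $\alpha_a$ is supported in $J$, and *outer* otherwise. In case (b), (F3) gives $J\neq\operatorname{supp}\beta$.

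*Step 1: $J$ is of finite type.* Apply Lemma 4.1 with $m_i=\beta_i$ for simple roots, all other $m_a=0$, and $z$ supported on $J$. Then $\bar z=z$ and $Q_m(z)=(\zeta,\zeta)$. This number is nonnegative. If it is zero, then $z$ is constant on each component of $\operatorname{supp}\beta$ and vanishes wherever $(\lambda,\alpha_i)>0$. In both cases this forces $z=0$. So the form is positive definite on the span of the $\alpha_i$, $i\in J$.

*Step 2: harmonic cochains.* The complex is finite-dimensional. It therefore suffices to show that a cochain $u$ of degree $p$ with $du=d^\dagger u=0$ is zero.

Let $B$ run over an orthonormal basis of $L(\lambda)\otimes\Lambda^{p-1}$ made of tensor products of weight vectors and monomials. There are unique expansions
$$u_a=\sum_Bu_{a,B}\,B,\qquad u_{a,B}=\sum_mz_a^{m,B}\,\partial_ax^m\in S,$$
with $z_a^{m,B}=0$ when $m_a=0$. If $z^{m,B}\ne0$, comparing weights gives
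$$r=\beta-\sum_am_a\alpha_a=\lambda-\operatorname{wt}B\in Q_+ . \tag{4.1}$$
Since $\|\partial_ax^m\|^2=m_a\,m!$ and $x_a\partial_ax^m=m_ax^m$, we have
$$Q(u)=\sum_{m,B}m!\,Q_m(z^{m,B}).$$
By Lemma 4.1, every term on the right side of Proposition 3.1 is nonnegative, so every term vanishes. Thus $Q_m(z^{m,B})=0$ for all $m$ and $B$. Also, viewing $u_{a,B}$ as a polynomial function on $\mathfrak n$,
$$\sum_ax_a([y,X])\,u_{a,B}(X)=0\qquad\text{for all }y,X\in\mathfrak n . \tag{4.2}$$

*Step 3: fix $B$, and suppose that all means $\bar z_i^{m,B}$ vanish, for all $m$. Then $u_{a,B}=0$ for all $a$.*

By Lemma 4.1, $v_i=0$ for $i\notin J$. Hence $u_{a,B}=0$ for outer $a$. Also $\zeta=0$ for every $m$, which says that $\sum_a\alpha_a(h)x_au_{a,B}=0$ for $h\in\mathfrak h$. So (4.2) holds for all $y\in\mathfrak b$, and only inner indices contribute to it.

Let $\mathfrak n_J\subset\mathfrak b_J$ be the nilradical and the Borel subalgebra of the finite-dimensional Levi subalgebra of $J$. Suppose that $x_i(X)\ne0$ for all $i\in J$. Then the projection $X_J$ of $X$ to $\mathfrak n_J$ is a regular nilpotent element, so $[\mathfrak b_J,X_J]=\mathfrak n_J$ by a classical theorem of Kostant. Now (4.2) gives $u_{a,B}(X)=0$ for inner $a$. Such $X$ are dense, so $u_{a,B}=0$.

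*Step 4: conclusion.* In case (a), Lemma 4.1 shows that all means vanish. By Step 3 all $u_a$ vanish, so $u=0$ because $p\ge1$.

In case (b), Lemma 4.1 shows that $\bar z_i^{m,B}$ is independent of $i$. Suppose that the monomial $B$ contains an outer index. By (4.1), $r_i>0$ for some $i\notin J$. Since $v_i=0$, the common mean is zero. By Step 3, $u_{a,B}=0$ for all $a$.

As $p\ge2$, any monomial of degree $p$ containing an outer index is a multiple of $\eta_aB$ for some such $B$. Hence $u$ involves only inner $\eta_a$, and $u_a=0$ for outer $a$. For $i\in\operatorname{supp}\beta\setminus J$, the definition of the mean now gives $\bar z_i^{m,B}=0$ for every $m$ and $B$. So all means vanish, and Step 3 gives $u=0$. ∎

**Proof of Theorem B.** Part 1 follows from Theorem 4.2(a) and (F2). Let $t$ record the internal degree. The Euler characteristic of $\Omega(L(\lambda))_\mu$ is $[e^\mu]\chi_\lambda\Delta=K_{\lambda\mu}(t)$. So $K_{\lambda\mu}$ is the Hilbert series of $H^0$, which proves part 2.

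For part 3 we follow [Bry] and [Slo1, §3]. Choose $h\in\mathfrak h$ with $\alpha_i(h)=1$ for all $i$. The polynomial functions on the affine space $h+\mathfrak n$ form a $\mathfrak b$-module, filtered by degree, with associated graded module $S$. Put
$$Z=\big(L(\lambda)\otimes\mathbb R[h+\mathfrak n]\big)^{\mathfrak n}_\mu .$$
By part 1 and the long exact sequences of the filtration, $\operatorname{gr}Z=H^0(\Omega(L(\lambda))_\mu)$. So $\operatorname{gr}Z$ has Hilbert series $K_{\lambda\mu}$, and $\dim Z=\dim L(\lambda)_\mu$ by (2.1).

View $\varphi\in Z$ as a polynomial map $h+\mathfrak n\to L(\lambda)$. The element $h+X\in\mathfrak b$ stabilizes the point $h+X$, so
$$(h+X)\cdot\varphi(h+X)=\mu(h)\,\varphi(h+X).$$
Comparing homogeneous components in $X$ gives
$$\varphi(h+X)=\sum_k(-D^{-1}X)^k\varphi(h).$$
Thus $\varphi\mapsto\varphi(h)$ is injective, hence an isomorphism $Z\to L(\lambda)_\mu$. It carries the degree filtration to $F^\bullet$. ∎

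## 5. A differential graded model for the correction factor

### 5.1. Models

Let $V$ be a direct sum of modules $L(\nu)$, with $\nu<0$ dominant and finitely many summands for each $\nu$. Place each summand in some cohomological degree and some positive internal degree. Let $\operatorname{Sym}V$ be the free graded-commutative algebra on $V$, with signs determined by the cohomological degree.

A **model** is a differential graded algebra
$$E=\operatorname{Sym}V\otimes S\otimes\Lambda,\qquad d_E=d+\theta,$$
with the following properties.

- The term $d$ is the differential of $\Omega(\operatorname{Sym}V)$.
- The term $\theta$ is a derivation of cohomological degree $1$ that vanishes on $S\otimes\Lambda$ and preserves weight and total internal degree.
- The image $\theta(V)$ lies in the ideal generated by the $x_a$ and $\operatorname{Sym}^2V$.

The weight spaces $E_\nu$ are finite-dimensional, and vanish unless $\nu\le0$. Define the *length* of a monomial as twice its degree in the $x_a$ plus its degree in $V$. Then $d$ preserves length and $\theta$ raises it. So the associated graded complex of the length filtration is $\Omega(\operatorname{Sym}V)$.

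For a weight $\mathfrak b$-module $N$ with weights bounded above, give $N\otimes E$ the differential
$$n\otimes\varepsilon\longmapsto\sum_ae_an\otimes\xi_a\varepsilon+n\otimes d_E\varepsilon .$$
For finite-dimensional $N$, put $E(N)=(N^*\otimes E)_0$. This is an exact contravariant functor, and $E(\mathbb R_\nu)=E_\nu$. A cocycle of $E(N)$ is a weight-preserving map $\varphi:N\to E$ such that
$$d_E\varphi(n)=\sum_a\xi_a\varphi(e_an). \tag{5.1}$$
We write $H^{p,k}$ for cohomology in cohomological degree $p$ and internal degree $k$.

Call $N$ **$i$-null** if, as a module over $\mathbb R\alpha_i^\vee\oplus\mathbb Re_i$, it is isomorphic to $F\otimes\mathbb R_{-1}$ for a finite-dimensional $\mathfrak{sl}_2$-module $F$. Here $\alpha_i^\vee$ acts on $\mathbb R_{-1}$ by $-1$. The set of weights of such a module is stable under $\nu\mapsto s_i\nu-\alpha_i$.

**Lemma 5.1.** *If $N$ is $i$-null, multiplication by $x_i$ induces isomorphisms*
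$$H^{p,k-1}\big(E(N\otimes\mathbb R_{\alpha_i})\big)\cong H^{p,k}\big(E(N)\big).$$

*Proof.* The element $x_i$ is a cocycle and is not a zero divisor. So we must show that $(N^*\otimes E/x_iE)_0$ is acyclic.

Let $\mathfrak u$ be the sum of the positive root spaces other than $\mathfrak g_{\alpha_i}$. Filter the complex by length plus the number of factors $\xi_a$ with $a\ne i$. The associated graded complex is the two-term complex
$$e_i:T_0\to T_{\alpha_i},\qquad T=N^*\otimes\operatorname{Sym}V\otimes S(\mathfrak u^*)\otimes\Lambda(\mathfrak u^*).$$
The last three factors are integrable modules for the $i$-th $\mathfrak{sl}_2$. Hence $T$ is an integrable $\mathfrak{sl}_2$-module tensored with $\mathbb R_{1}$. In an integrable $\mathfrak{sl}_2$-module, the raising operator maps weight $-1$ bijectively to weight $1$. So the displayed map is bijective. ∎

**Lemma 5.2.** *If $H^{p,k}(E_\nu)\ne0$, then $H^{p',k'}(E_{\nu'})\ne0$ for some dominant $\nu'$ and some $p'\le p$, $k'\le k$. If $\nu$ is a weight of $L(\kappa)$, then $\nu'$ can be chosen to be a weight of $L(\kappa)$.*

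*Proof.* Suppose that $n=-\langle\nu,\alpha_i^\vee\rangle>0$. Let $N$ be the $e_i$-string with weights $\nu,\nu+\alpha_i,\dots,\nu+(n-1)\alpha_i$, on which the other positive root spaces act by zero. It is $i$-null. Let $N'$ be the kernel of $N\to\mathbb R_\nu$. There is an exact sequence
$$H^{p-1,k}(E(N'))\to H^{p,k}(E_\nu)\to H^{p,k}(E(N))\cong H^{p,k-1}(E(N\otimes\mathbb R_{\alpha_i})).$$
So for some $j$ with $1\le j\le n$, the complex $E_{\nu+j\alpha_i}$ has cohomology in bidegree $(p-1,k)$ or $(p,k-1)$.

The weight $\nu+j\alpha_i$ lies on the string from $\nu$ to $s_i\nu$, so it is a weight of $L(\kappa)$ whenever $\nu$ is. Repeat this step. The process ends at a dominant weight, because the weights of $E$ are at most $0$. ∎

**Lemma 5.3.** *Suppose that $H^{*,j}(E_\nu)=0$ for all dominant $\nu<0$ and all $j<k$. Let $\kappa<0$ be dominant. Then every cocycle in $E_\kappa$ of bidegree $(p,k)$ is the value at the highest weight vector of a weight-preserving map $\varphi:L(\kappa)\to E$ that satisfies (5.1) and takes values in bidegree $(p,k)$.*

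*Proof.* By Lemma 5.2,
$$H^{*,k-1}(E_\nu)=0\quad\text{for every weight }\nu\text{ of }L(\kappa). \tag{5.2}$$
Start from the highest weight line and repeatedly apply the operation $N\mapsto N'$ of (F5), using every $i$ infinitely often. The resulting modules exhaust $L(\kappa)$. So it suffices to extend cocycles from $N$ to $N'$.

We claim that $N'/N$ is $i$-null. Let $F(n)$ be the irreducible $\mathfrak{sl}_2$-module of highest weight $n$, with $F(-1)=0$. Decomposing $N$ into $e_i$-strings gives
$$N=\bigoplus_sF(a_s)\otimes\mathbb R_{b_s}.$$
The inclusion of the $s$-th summand in $N'$ corresponds to a nonzero highest weight vector of weight $b_s$ in $F(a_s)^*\otimes N'$. Hence $b_s\ge0$, and the inclusions extend to a surjection
$$\bigoplus_sF(a_s)\otimes F(b_s)\to N' .$$
By the dimension formula in (F5), this is an isomorphism. So $N'/N\cong\bigoplus_sF(a_s)\otimes F(b_s-1)\otimes\mathbb R_{-1}$, as claimed.

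If $\nu$ is a weight of $N'/N$, then $\nu+\alpha_i=s_i(s_i\nu-\alpha_i)$ is a weight of $L(\kappa)$. By Lemma 5.1 and (5.2), $E(N'/N)$ is acyclic in internal degree $k$. In that degree the surjection $E(N')\to E(N)$ has acyclic kernel, so it is surjective on cocycles. ∎

### 5.2. The construction

**Theorem 5.4.** *There is a model $E$ with the following properties.*

1. *$E_\nu$ is acyclic for every dominant $\nu\ne0$.*
2. *$H^p(E)=0$ for $p<0$.*
3. *Every summand $L(\nu)$ of $V$ has cohomological degree at most $0$, and $\operatorname{supp}\nu$ is connected.*
4. *The graded Euler characteristic of $E$ is $P_0\Delta$.*

*Proof.* We construct models $E^0\subset E^1\subset\cdots$. The summands of $V$ in $E^k$ will have internal degree at most $k$, and we will have
$$H^{*,j}(E^k_\nu)=0\quad\text{for all dominant }\nu<0\text{ and all }j\le k. \tag{5.3}$$
Take $E^0=S\otimes\Lambda$. It satisfies (5.3) by (F4).

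Suppose that $E^{k-1}$ is given. For each dominant $\nu<0$ and each $p$, choose cocycles representing a basis of $H^{p,k}(E^{k-1}_\nu)$. Extend each of them to a map $\varphi:L(\nu)\to E^{k-1}$ by Lemma 5.3. For each $\varphi$, adjoin a copy $\{\hat v:v\in L(\nu)\}$ of $L(\nu)$ in bidegree $(p-1,k)$, with
$$d_E\hat v=\sum_a\xi_a\,\widehat{e_av}+\varphi(v).$$
Equation (5.1) gives $d_E^2=0$. The older summands of $V$ have internal degree less than $k$, so $\varphi(v)$ lies in the ideal generated by the $x_a$ and $\operatorname{Sym}^2V$. This defines a model $E^k$.

The quotient $E^k/E^{k-1}$ vanishes in internal degrees below $k$. In internal degree $k$, it is the Chevalley–Eilenberg complex of $\mathfrak n$ with coefficients in the new summands. By (F4), its cohomology of dominant weight in that degree has the new highest weight vectors as a basis. The connecting homomorphism sends them to the chosen basis classes. This proves (5.3).

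By induction, the internal degree of an element of weight $\nu$ is at most the height of $-\nu$. So each weight space stabilizes, and $E=\bigcup E^k$ is a model satisfying property 1. Since $E_0=\mathbb R$, Lemma 5.2 gives property 2.

The Euler characteristic of $E$ is $\Pi\Delta$, where $\Pi$ is the Euler characteristic of $\operatorname{Sym}V$. The series $\Pi$ is $W$-invariant, and $\Pi\Delta$ has dominant part $1$ by property 1. Lemma 2.1 gives $\Pi=P_0$, which is property 4.

It remains to prove property 3, by induction on $k$. Assume it for $E^{k-1}$, and let $\nu<0$ be dominant. We must show that $H^{p,k}(E^{k-1}_\nu)$ vanishes for $p\ge2$, and vanishes for all $p$ if $\operatorname{supp}\nu$ is disconnected.

*Case 1: $\operatorname{supp}\nu$ is disconnected.* All weights of the free generators of $E^{k-1}$ have connected support. For roots this is standard. For $V$, it holds at the highest weights by induction. It persists under applying the $f_i$, because $f_i$ kills any weight vector whose support neither contains nor is adjacent to $i$. Indeed, such a vector is killed by both $e_i$ and $\alpha_i^\vee$.

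Write $\nu=\nu_1+\nu_2$, where $\nu_1,\nu_2<0$ have disjoint, nonadjacent supports. The preceding observation gives an isomorphism of complexes
$$E^{k-1}_{\nu}\cong E^{k-1}_{\nu_1}\otimes E^{k-1}_{\nu_2}. \tag{5.4}$$
Both $\nu_1$ and $\nu_2$ are dominant. By (5.3), the cohomology of the tensor product lies in internal degrees at least $2k>k$.

*Case 2: $\operatorname{supp}\nu$ is connected and not affine.* Use the length filtration and decompose $\operatorname{Sym}V$ by (F2). The associated graded complex of $E^{k-1}_\nu$ is a direct sum of $\Omega(L(0))_\nu$ and of complexes $\Omega(L(\nu'))_\nu$ with $\nu\le\nu'<0$. Each $L(\nu')$ is placed in a cohomological degree at most $0$.

No pair $(\nu',\nu)$ here has a bad component. By Lemma 2.2 such a component would be all of $\operatorname{supp}\nu$. Then (F3), applied to $-\nu'$, would make $\operatorname{supp}\nu$ affine.

So Theorem 4.2(a) applies to the summands with $\nu'<0$, and Theorem 4.2(b) applies to $\Omega(L(0))_\nu$. Hence $H^p(E^{k-1}_\nu)=0$ for $p\ge2$.

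*Case 3: $\Gamma=\operatorname{supp}\nu$ is connected and affine.* Let $\delta$ be its null root. By (F3), the dominant weights below $0$ that are supported in $\Gamma$ are the $-n\delta$, $n>0$. The only weight of $L(-n\delta)$ supported in $\Gamma$ is its highest weight.

Put $A^j=\bigoplus_{n\ge0}E^j_{-n\delta}$. It follows that $A^j$ is obtained from $A^{j-1}$ by freely adjoining variables whose differentials represent a basis of $H^{*,j}(A^{j-1})$.

By (F6), applied to $\Gamma$, the algebra $H(A^0)$ is free on generators of cohomological degrees $0$ and $1$. We claim that $H(A^j)$ is free on those generators whose internal degree exceeds $j$.

Assume this for $j-1$. Then $H^{*,j}(A^{j-1})$ is the span of the generators of internal degree $j$. Filter $A^j$ by degree in the new variables. The first page of the spectral sequence is the Koszul complex of the free algebra $H(A^{j-1})$ with respect to these generators. In characteristic zero its cohomology is the quotient by these generators, concentrated in filtration degree zero. This proves the claim.

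In particular, $H^{*,k}(A^{k-1})$ lies in cohomological degrees $0$ and $1$. This completes the induction. ∎

## 6. Proof of Theorem A

Let $E$ be the model of Theorem 5.4, and consider the finite-dimensional complex
$$\mathcal C=(L(\lambda)\otimes E)_\mu .$$
By Theorem 5.4(4) and Lemma 2.1,
$$\sum_{p,k}(-1)^pt^k\dim H^{p,k}(\mathcal C)=[e^\mu]\,\chi_\lambda P_0\Delta=M_{\lambda\mu}(t).$$
We show that $H^p(\mathcal C)=0$ for $p\ne0$.

**Suppose first that $(\lambda,\mu)$ has a bad component $\Gamma$.** Write $\lambda-\mu=\gamma+\beta'$, where $\gamma$ is the part supported on $\Gamma$. For $i\in\Gamma$, the operator $f_i$ kills the highest weight vector of $L(\lambda)$ and commutes with $f_j$ for $j\in\operatorname{supp}\beta'$. So for every weight $\kappa\ge\mu$ of $L(\lambda)$, the support of $\lambda-\kappa$ is disjoint from $\Gamma$.

The generators of $E$ have weights of connected support. As in (5.4), it follows that
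$$\mathcal C\cong E_{-\gamma}\otimes(L(\lambda)\otimes E)_{\lambda-\beta'} .$$
The weight $-\gamma$ is nonzero, and it is dominant by the proof of Lemma 2.2. By Theorem 5.4(1), $\mathcal C$ is acyclic.

**Now suppose that there is no bad component.** Filter $L(\lambda)$ by the height of its weights. The associated graded complex of $\mathcal C$ is
$$\bigoplus_\kappa L(\lambda)_\kappa\otimes E_{\mu-\kappa}.$$
By Theorem 5.4(2), $H^p(\mathcal C)=0$ for $p<0$.

Next filter $E$ by length. The associated graded complex of $\mathcal C$ is $\Omega(L(\lambda)\otimes\operatorname{Sym}V)_\mu$. By (F2) and Theorem 5.4(3), this is a direct sum of complexes $\Omega(L(\lambda'))_\mu$ with $\mu\le\lambda'\le\lambda$, each $L(\lambda')$ being placed in a cohomological degree at most $0$. By Lemma 2.2, no pair $(\lambda',\mu)$ has a bad component. Theorem 4.2(a) now gives $H^p(\mathcal C)=0$ for $p>0$.

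In both cases,
$$M_{\lambda\mu}(t)=\sum_kt^k\dim H^{0,k}(\mathcal C)\in\mathbb N[t].$$
The value at $t=1$ is given by (2.1). ∎

## References

- [Bez] R. Bezrukavnikov, *Cohomology of tilting modules over quantum groups and t-structures on derived categories of coherent sheaves*, Invent. Math. 166 (2006).
- [BF] A. Braverman, M. Finkelberg, *Pursuing the double affine Grassmannian I*, Duke Math. J. 152 (2010).
- [BGR16] N. Bardy-Panse, S. Gaussent, G. Rousseau, *Iwahori–Hecke algebras for Kac–Moody groups over local fields*, Pacific J. Math. 285 (2016).
- [BGR19] N. Bardy-Panse, S. Gaussent, G. Rousseau, *Macdonald's formula for Kac–Moody groups over local fields*, Proc. London Math. Soc. 119 (2019).
- [BK] A. Braverman, D. Kazhdan, *The spherical Hecke algebra for affine Kac–Moody groups I*, Ann. of Math. 174 (2011).
- [BKP] A. Braverman, D. Kazhdan, M. Patnaik, *Iwahori–Hecke algebras for p-adic loop groups*, Invent. Math. 204 (2016).
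- [Bro] B. Broer, *Line bundles on the cotangent bundle of the flag variety*, Invent. Math. 113 (1993).
- [Bry] R. K. Brylinski, *Limits of weight spaces, Lusztig's q-analogs, and fiberings of adjoint orbits*, J. Amer. Math. Soc. 2 (1989).
- [DLM] D. Davis, I. Losev, C. Morton-Ferguson, *A bar operation on the double affine Hecke algebra*, arXiv:2609.23866.
- [FGT] S. Fishel, I. Grojnowski, C. Teleman, *The strong Macdonald conjecture and Hodge theory on the loop Grassmannian*, Ann. of Math. 168 (2008).
- [FT] E. Frenkel, C. Teleman, *Self-extensions of Verma modules and differential forms on opers*, Compos. Math. 142 (2006).
- [GL] H. Garland, J. Lepowsky, *Lie algebra homology and the Macdonald–Kac formulas*, Invent. Math. 34 (1976).
- [GR] S. Gaussent, G. Rousseau, *Spherical Hecke algebras for Kac–Moody groups over local fields*, Ann. of Math. 180 (2014).
- [HKP] T. Haines, R. Kottwitz, A. Prasad, *Iwahori–Hecke algebras*, arXiv:math/0309168.
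- [HP] A. Hébert, P. Philippe, *On affine Kazhdan–Lusztig R-polynomials for Kac–Moody groups*, arXiv:2410.04872.
- [Kac] V. Kac, *Infinite Dimensional Lie Algebras*, 3rd ed., Cambridge University Press, 1990.
- [Kat] S. Kato, *Spherical functions and a q-analogue of Kostant's weight multiplicity formula*, Invent. Math. 66 (1982).
- [Kum] S. Kumar, *Kac–Moody Groups, their Flag Varieties and Representation Theory*, Birkhäuser, 2002.
- [Lus] G. Lusztig, *Singularities, character formulas, and a q-analog of weight multiplicities*, Astérisque 101–102 (1983).
- [MPW] D. Muthiah, A. Puskás, I. Whitehead, *Correction factors for Kac–Moody groups and t-deformed root multiplicities*, Math. Z. 296 (2020).
- [Mut] D. Muthiah, *Double-affine Kazhdan–Lusztig polynomials via masures*, arXiv:1910.13694.
- [Slo1] W. Slofstra, *A Brylinski filtration for affine Kac–Moody algebras*, Adv. Math. 229 (2012); arXiv:1012.2095.
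- [Slo2] W. Slofstra, *Twisted strong Macdonald theorems and adjoint orbits*, arXiv:1105.2971.
- [Vis] S. Viswanath, *Kostka–Foulkes polynomials for symmetrizable Kac–Moody algebras*, Sém. Lothar. Combin. 58 (2008), B58f.
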